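\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{theo}{Theorem}
\newtheorem{lemm}{Lemma}
\theoremstyle{remark}
\newtheorem{rema}{Remark}
\theoremstyle{definition}
\newtheorem{exam}{Example}
\newtheorem{nota}{Notation}

\def\C{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\UU{{\rm U}}
\def\SU{{\rm SU}}
\def\SL{{\rm SL}}
\def\tX{\widetilde X}

\begin{document}
\title[Commutator width of anisotropic groups]
{On the commutator width of anisotropic algebraic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the group of rational points of a simple algebraic group can
have infinite commutator width. This happens for the unit quaternions over
$\Q(x_1,x_2,\ldots)$, and for suitable forms of the classical groups and of
$E_6$ and $E_7$. The same holds for every nontrivial word in the commutator
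subgroup of a free group.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\label{sect:intro}
Let $w$ be an element of the free group on $d$ letters, and let $\Gamma$ be a
group. The values of $w$ on $\Gamma^d$ generate a subgroup $w(\Gamma)$.
The \emph{$w$-length} of $g\in w(\Gamma)$ is the least $l$ such that $g$ is a
product of $l$ values of $w^{\pm1}$, and the \emph{$w$-width} of $\Gamma$ is the
supremum of these lengths. For $w=[x,y]$ this is the commutator width.
We call $w$ a \emph{commutator word} if it lies in the commutator subgroup of
the free group.

Suppose that $\Gamma=G(K)$, where $G$ is a simple algebraic group over a
field $K$. (Throughout, simple means absolutely almost simple and simply
connected.) Every element of $\Gamma$ is a commutator if $K$ is algebraically
closed \cite{ree}, or if $K=\R$ and $G$ is anisotropic \cite{goto}.
There are absolute bounds for the width when $G$ is split.
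For anisotropic groups over general fields the problem has remained open; see
the surveys \cite{kkp} and \cite{gkp}. The basic question is whether the width
is always finite.

We answer this in the negative. Let $\UU_n$ be the unitary group over $\Q$ of
the standard hermitian form on $\Q(i)^n$. It contains, as an upper left block,
the group $\SU_2$ of Hamilton quaternions of norm one. Our main result is the
following.

\begin{theo}
\label{th:main}
Let $w$ be a nontrivial commutator word in $d$ letters. There is an integer
$c=c(w)$ with the following property. For every $N\ge1$ there is an element
$$g_N\in w\bigl(\SU_2(\Q(x_1,\ldots,x_{cN}))\bigr)$$
whose $w$-length in $\UU_n(\R(x_1,x_2,\ldots))$ is at least $N/(dn^2)$, for all
$n\ge2$. Hence every group $\Gamma$ with
$$\SU_2(\Q(x_1,x_2,\ldots))\subseteq\Gamma\subseteq\UU_n(\R(x_1,x_2,\ldots))$$
has infinite $w$-width.
\end{theo}

The most concrete case is Example \ref{exam:quat}. Let $k$ be a multiple of $4$,
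and let $A_1,B_1,\ldots,A_k,B_k$ be independent generic quaternions of norm one.
Then
$$[A_1,B_1]\cdots[A_k,B_k]$$
is not a product of fewer than $k/6$ commutators of norm one quaternions with
rational functions as coordinates. Yet this element is a single commutator
over every real closure of the function field.

Theorem \ref{th:ordered} gives the same phenomenon over a subfield of $\R$
with only one ordering. Theorem \ref{th:types} gives examples in every type
other than $G_2$, $F_4$ and $E_8$.

The obstruction is a characteristic number. An expression of length $l$ for
$g_N$ is a rational map to a power of $\UU_n$. Since $\UU_n(\R)$ is compact, this
map becomes continuous on the real points of a birational model, and the
change of model preserves fundamental classes modulo $2$. A commutator word is
null-homotopic in the stable unitary group. Comparing two null-homotopies, we
get a virtual vector bundle, one of whose Chern numbers is odd. This forces the
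target to have large dimension.

In an Appendix we use the same models to construct a subgroup of index $2$ in
$\SU_2(\Q(x,y,z))$ which is dense with respect to every finite set of absolute
values. Over a number field, Margulis's theorem excludes such subgroups.

The closest earlier results known to us are these.
\begin{itemize}
\item[(i)] \emph{Split groups.}
Commutators in Chevalley groups are treated by Ellers and Gordeev \cite{eg}.
By Hui, Larsen and Shalev \cite{hls}, over an infinite field every noncentral
element is a product of four values of any nontrivial word.
\item[(ii)] \emph{Anisotropic groups over local fields.}
Every word has finite width in a compact $p$-adic analytic group
\cite{jaikin}. The same is true in a compact simple Lie group, as follows from
\cite{borel}, although there is no bound independent of the word \cite{thom}.
\item[(iii)] \emph{Groups over rings.}
Dennis and Vaserstein \cite{dv}, using work of van der Kallen \cite{vdk}, showed
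that $\SL_n(\C[x])$ has infinite commutator width for $n\ge3$. By (i), this does
not persist over the field of fractions. Phillips \cite{phillips} gave
topological lower bounds for the number of exponentials needed to express a
continuous unitary matrix function.
\end{itemize}
The use of topology modulo $2$ on real birational models to prove algebraic
lower bounds comes from the work of Sch\"ulting \cite{schulting} and Swan
\cite{swan} on generators of ideals in Pr\"ufer domains. The cases left open here
are listed at the end of Section \ref{sect:other}.

\section{Geometry}
\label{sect:geom}
Varieties are integral. Homology and cohomology have coefficients in $\Z/2$,
and $I$ denotes $[0,1]$. If $X$ is a smooth real variety, then $X(\R)$ is a
manifold of dimension $\dim X$, and the real points of any nonempty Zariski open
subset are dense in it.

\begin{prop}
\label{prop:model}
Let $X$ be a smooth real variety and $L$ a finite extension of $\R(X)$.
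Let $Y$ be an affine real variety with $Y(\R)$ compact, and let $y\in Y(L)$.
Then there are a smooth real variety $\tX$ with function field $L$, and morphisms
$$\pi\colon\tX\to X,\qquad f\colon\tX\to Y$$
inducing the inclusion $\R(X)\subseteq L$ and the point $y$, such that
\begin{itemize}
\item[(i)] the map $\tX(\R)\to X(\R)$ is proper;
\item[(ii)] $\pi$ is finite \'etale of degree $[L:\R(X)]$ over a dense open subset
$X^\circ\subseteq X$.
\end{itemize}
Suppose further that $L=\R(X)$ and that $y$ is equivariant for given involutions
of $X$ and $Y$. Then $\tX$ can be chosen with an involution for which $\pi$ and $f$
are equivariant.
\end{prop}

\begin{proof}
Let $X'$ be the normalisation of $X$ in $L$, and let $X''\subseteq X'\times Y$ be the
Zariski closure of the graph of $y$. The map $X''(\R)\to X'(\R)$ is proper because
$Y(\R)$ is compact. Let $\tX\to X''$ be a resolution of singularities. Proper
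morphisms are proper on real points, so (i) holds.

The morphism $\tX\to X'$ is an isomorphism over a dense open subset of $X'$.
Removing from $X$ the image of its complement, and the branch locus of $X'\to X$,
we get (ii). For the last assertion we use a functorial resolution
\cite[Chap.~3]{kollar}.
\end{proof}

\begin{lemm}
\label{lem:degree}
Let $\pi\colon\widetilde M\to M$ be a proper map between manifolds without boundary
of the same dimension, which is a diffeomorphism over a dense open subset of $M$.
Then $\pi_*[\widetilde M]=[M]$ in Borel--Moore homology, and
$\pi^*\colon H^*(M)\to H^*(\widetilde M)$ is injective.
\end{lemm}

\begin{proof}
The first assertion can be checked near one point of each component of $M$.
The second follows from $\pi_*(\pi^*a\cap[\widetilde M])=a\cap[M]$ and Poincar\'e
duality.
\end{proof}

\section{Word maps}
\label{sect:words}

\begin{nota}
\label{nota:nu}
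Fix a nontrivial commutator word $w$ in $d$ letters. For a group or algebraic
group $G$, define $\nu_l\colon G^{2dl}\to G$ by
$$\nu_l(a_1,b_1,\ldots,a_l,b_l)=w(a_1)w(b_1)^{-1}\cdots w(a_l)w(b_l)^{-1}
\qquad(a_j,b_j\in G^d).$$
Since $w(1,\ldots,1)=1$, every element of $w$-length at most $l$ is a value of $\nu_l$.
\end{nota}

\begin{prop}
\label{prop:lift}
Let $G$ be a simple real algebraic group with $G(\R)$ compact.
\begin{itemize}
\item[(i)] There are a point $a\in G(\R)^d$, a neighbourhood $V$ of $1$ in $G(\R)$,
and a smooth map $s\colon V\to G(\R)^{2d}$ with $\nu_1\circ s={\rm id}_V$ and $s(1)=(a,a)$.
\item[(ii)] Let $A$ be a closed manifold and $b\colon A\times I\to G(\R)$ a smooth map,
equal to $1$ on $A\times\{0\}$. Then for some $r$ there is a smooth map
$\tilde b\colon A\times I\to G(\R)^{2dr}$, constant on $A\times\{0\}$, with
$\nu_r\circ\tilde b=b$.
\end{itemize}
\end{prop}

\begin{proof}
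By Borel's theorem \cite{borel}, a nontrivial word defines a dominant morphism
$G^d\to G$ for every connected semisimple group $G$. The set $G(\R)^d$ is Zariski
dense, so $w$ is a submersion at some $a\in G(\R)^d$. Then $\nu_1$ is a submersion
at $(a,a)$ and takes the value $1$ there. This gives (i).

For (ii), put
$$b_j(z,t)=b\bigl(z,(j-1)t/r\bigr)^{-1}\,b\bigl(z,jt/r\bigr)\qquad(1\le j\le r).$$
Then $b=b_1\cdots b_r$ and $b_j(z,0)=1$. For large $r$ all the $b_j$ take values in
$V$, by uniform continuity. We take $\tilde b=(s\circ b_1,\ldots,s\circ b_r)$.
\end{proof}

Let $U=\bigcup_n\UU_n(\R)$ be the stable unitary group.

\begin{prop}
\label{prop:null}
For every commutator word $v$ in $m$ letters, the word map
$v\colon\UU_n(\R)^m\to U$ is null-homotopic. In particular this holds for $\nu_l$.
\end{prop}

\begin{proof}
For a compact space $A$, the homotopy classes of maps $A\to U$ form an abelian
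group under pointwise multiplication, namely $K^{-1}(A)$; see \cite{atiyah}.
The class of the word map is the value of $v$ on the classes of the $m$
projections, so it is trivial.
\end{proof}

\section{Loops and Chern classes}
\label{sect:chern}
We recall the facts that we need from \cite{atiyah} and \cite{bott}.
The loop space $\Omega U$ is weakly equivalent to $\Z\times BU$. So a continuous map
$\theta$ from a manifold $A$ to $\Omega U$ has Chern classes modulo $2$,
$$c_N(\theta)\in H^{2N}(A).$$
For compact $A$ the homotopy classes of such maps form the group $K^0(A)$.
Addition is induced by concatenation of loops, and equally by pointwise
multiplication. In particular, composing $\theta$ with a fixed loop does not change
its Chern classes. Finally, $\pi_3(\SU_2(\R))\to\pi_3(U)=\widetilde K^0(S^2)$ is an
isomorphism.

\begin{nota}
\label{nota:b}
Regard $S^2$ as the set of purely imaginary unit quaternions, and define
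$$b\colon S^2\times I\to\SU_2(\R),\qquad b(z,t)=\exp(\pi tz)\exp(-\pi t\,\mathbf i).$$
This map equals $1$ when $t=0$, $t=1$ or $z=\mathbf i$. The induced map
$S^3\to\SU_2(\R)$ has degree $\pm1$, since $(z,t)\mapsto\exp(\pi tz)$ identifies the
suspension of $S^2$ with $\SU_2(\R)$. We put $J=(S^2)^N$.
\end{nota}

\begin{lemm}
\label{lem:chern}
Let $\theta_N\colon J\to\Omega U$ send $(z_1,\ldots,z_N)$ to the loop
$t\mapsto b(z_1,t)\cdots b(z_N,t)$. Then $\langle c_N(\theta_N),[J]\rangle=1$.
\end{lemm}

\begin{proof}
The class of $\theta_N$ in $K^0(J)$ is the sum of the pull-backs of a generator of
$\widetilde K^0(S^2)$ under the $N$ projections. Its total Chern class modulo $2$ is
$\prod_j(1+e_j)$, where $e_j$ is the generator of $H^2$ of the $j$-th factor.
\end{proof}

The next statement is the source of the lower bounds.

\begin{prop}
\label{prop:bound}
Let $X$ be a connected real algebraic group and $g\colon X\to\UU_n$ a morphism of real
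varieties. Let $h\colon J\times I\to X(\R)$ be a smooth map such that
\begin{itemize}
\item[(a)] $h$ is constant on $J\times\{0\}$;
\item[(b)] $g\circ h=1$ on $J\times\{0,1\}$, and the resulting map
$\theta\colon J\to\Omega U$ satisfies $\langle c_N(\theta),[J]\rangle=1$.
\end{itemize}
Let $Y$ be a smooth affine real variety with $Y(\R)$ compact, and let
$\mu\colon Y\to\UU_n$ be a morphism such that $Y(\R)\to U$ is null-homotopic.
Suppose that $g$, viewed as an element of $\UU_n(\R(X))$, lies in $\mu(Y(L))$ for an
extension $L$ of odd degree of a rational function field $\R(X)(t_1,\ldots,t_m)$.
Then $\dim Y\ge2N$.
\end{prop}

\begin{proof}
Replacing $X$ by $X\times\mathbb G_a^m$ and $h$ by $(h,0)$, we may assume $m=0$.
Proposition \ref{prop:model} gives $\pi\colon\tX\to X$ and $f\colon\tX\to Y$ with
\begin{equation}
\label{eqn:square}
\mu\circ f=g\circ\pi.
\end{equation}
Choose paths $\alpha_y$ in $U$ from $\mu(y)$ to $1$, depending continuously on
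$y\in Y(\R)$. Let $B\subset\UU_n(\R)$ be a small open ball about $1$. For $u\in B$ let
$\beta_u$ be the radial path from $u$ to $1$. We compose paths from left to right
and denote reversal by a bar. On the open set $Y_B=\mu^{-1}(B)\subseteq Y(\R)$ we
have a map
$$\xi\colon Y_B\to\Omega U,\qquad y\mapsto\bar\alpha_y\cdot\beta_{\mu(y)}.$$
Assume that $\dim Y<2N$. Then $H^{2N}(Y_B)=0$, so $c_N(\xi)=0$.

For $a\in X(\R)$ let $h_a=a\cdot h$ be the translate of $h$. The map
$$X(\R)\times(J\times I)\times\tX(\R)\to X(\R)\times X(\R),\qquad
(a,p,x)\mapsto(h_a(p),\pi(x))$$
is transverse to the diagonal, and so is its restriction to the boundary.
By parametric transversality \cite[Chap.~3]{hirsch}, for almost all $a$ both $h_a$
and its restriction to $J\times\{0,1\}$ are transverse to $\pi$. For almost all $a$ the
point $h_a(J\times\{0\})$ lies in $X^\circ(\R)$. We choose $a$ with these properties in a
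ball about the identity, so small that $g\circ h_{a'}$ maps $J\times\{0,1\}$ into $B$ for
every $a'$ in the ball.

Now consider
$$W=\{\,(z,t,x)\in J\times I\times\tX(\R)\mid h_a(z,t)=\pi(x)\,\}.$$
This is a manifold of dimension $2N+1$, compact by Proposition \ref{prop:model}(i).
Its boundary is $W_0\sqcup W_1$, where $W_t$ is the part over $J\times\{t\}$.
Let $\gamma_{z,t}$ be the path which follows $t'\mapsto g(h_a(z,t'))$ for $t\le t'\le1$
and then goes radially to $1$. By \eqref{eqn:square}, the formula
$$\eta(z,t,x)=\bar\alpha_{f(x)}\cdot\gamma_{z,t}$$
defines a continuous map $\eta\colon W\to\Omega U$. Since $[W_0]=[W_1]$ in $H_{2N}(W)$,
\begin{equation}
\label{eqn:cobordism}
\langle c_N(\eta),[W_0]\rangle=\langle c_N(\eta),[W_1]\rangle.
\end{equation}

On $W_1$ the point $f(x)$ lies in $Y_B$, and $\eta$ agrees with $\xi\circ f$ up to
reparametrisation. So the right side of \eqref{eqn:cobordism} is $0$.

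The fibre of $\pi$ over a real point of $X^\circ$ is \'etale of odd degree, so it has an
odd number of real points. Hence $W_0$ consists of an odd number of copies of $J$,
with $x$ constant on each. On each copy, $\eta$ differs up to homotopy by a fixed loop
from the map
$$z\mapsto\bar\beta_{g(h_a(z,0))}\cdot\gamma_{z,0}.$$
Moving $a$ to the identity inside the chosen ball deforms this map to $\theta$.
By (b), the left side of \eqref{eqn:cobordism} is $1$. This is a contradiction.
\end{proof}

\section{The unitary case}
\label{sect:unitary}
Apply Proposition \ref{prop:lift}(ii) to $\SU_2$ and the map $b$ of
Notation \ref{nota:b}. This gives an integer $r$, depending only on $w$, and a lift
$\tilde b\colon S^2\times I\to\SU_2(\R)^{2dr}$. Put
$$c=6dr,\qquad X_N=\SU_2^{\,2drN},\qquad g_N=\nu_{rN}\colon X_N\to\SU_2.$$
The variety $\SU_2$ is a three-dimensional quadric with a rational point, so
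$\Q(X_N)=\Q(x_1,\ldots,x_{cN})$. As an element of $\SU_2(\Q(X_N))$, the morphism $g_N$
is the value of $\nu_{rN}$ on the projections. Thus it lies in $w(\SU_2(\Q(X_N)))$.

\begin{prop}
\label{prop:unitary}
Let $m\ge cN$, and let $L$ be an extension of odd degree of $\R(x_1,\ldots,x_m)$.
If $g_N$ is a value of $\nu_l$ on $\UU_n(L)$, then $l\ge N/(dn^2)$.
\end{prop}

\begin{proof}
Define $h\colon J\times I\to X_N(\R)$ by
$$h(z_1,\ldots,z_N,t)=\bigl(\tilde b(z_1,t),\ldots,\tilde b(z_N,t)\bigr).$$
It is constant on $J\times\{0\}$, and $g_N\circ h$ is the family of loops $\theta_N$ of
Lemma \ref{lem:chern}. By Proposition \ref{prop:null} we may apply
Proposition \ref{prop:bound} with $Y=\UU_n^{2dl}$ and $\mu=\nu_l$. It gives
$2dln^2\ge2N$.
\end{proof}

Theorem \ref{th:main} follows, since an expression for $g_N$ in
$\UU_n(\R(x_1,x_2,\ldots))$ involves only finitely many variables.
It applies in particular to the compact groups of types $A$ and $C$.
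For these groups we also see that the $w$-width over $\R(x_1,\ldots,x_m)$ grows at
least linearly with $m$.

For the commutator itself the constant can be made explicit.

\begin{exam}
\label{exam:quat}
Let $N$ be even, let $k=2N$, and let $g\colon\SU_2^{2k}\to\SU_2$ be the product of $k$
commutators.

The commutator map $\SU_2(\R)^2\to\SU_2(\R)$ is proper and surjective. The cokernel
of its differential at a pair is isomorphic to the common centraliser of the pair
in the Lie algebra. This is zero when the pair does not commute. So the map is a
fibre bundle over $\SU_2(\R)\smallsetminus\{1\}\cong\R^3$, and it has a smooth section
$s$ there.

For $(z,t)\in S^2\times I$ the quaternion $u(z,t)=-\exp(\pi tz/2)$ is different from $1$.
Its square is $\exp(\pi tz)$, and $u(z,0)=-1$. Let $h(z_1,\ldots,z_N,t)$ consist of the
pairs $s(u(z_j,t))$, each taken twice. Then $h$ is constant on $J\times\{0\}$, and
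$$g\circ h=\prod_{j=1}^N\exp(\pi tz_j)
=\Bigl(\prod_{j=1}^N\epsilon^{j-1}\,b(z_j,t)\,\epsilon^{1-j}\Bigr)\epsilon^N,
\qquad\epsilon=\exp(\pi t\,\mathbf i).$$
The last factor is a fixed loop, as $N$ is even. The conjugations can be removed by
a homotopy through families of loops, because $b=1$ at both ends of $I$.
So $h$ satisfies the hypotheses of Proposition \ref{prop:bound}, by
Lemma \ref{lem:chern}.

Take $Y=\SU_2^{2l}$, with $\mu$ the product of $l$ commutators. If $g$ is a product of
$l$ commutators in $\SU_2(\R(x_1,x_2,\ldots))$, we conclude that $6l\ge k$.
\end{exam}

\section{Other fields and other groups}
\label{sect:other}
The fields in Theorem \ref{th:main} have many orderings. We can remove all but one
by adjoining function fields of quadrics, in the manner of Hoffmann's construction
of fields with given Pythagoras number \cite{hoffmann}.

\begin{theo}
\label{th:ordered}
There is a countable field $F\subset\R$, in which every positive element is a sum of
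squares, such that $\SU_n(F)$ has infinite $w$-width for every $n\ge2$ and every
nontrivial commutator word $w$.
\end{theo}

\begin{proof}
Call a proper scheme over a field \emph{even} if all its closed points have even
degree. By specialisation, this property is preserved by purely transcendental
extensions.

We also use a theorem of Karpenko and Merkurjev \cite{km}. Let $Q$ be an anisotropic
projective quadric over a field $K$ of characteristic $0$, with first Witt index
$i_1(Q)$. Let $Z$ be an even complete $K$-variety which is not even over $K(Q)$. Then
$$\dim Z\ge\dim Q-i_1(Q)+1.$$
The right side is at least $\frac12\dim Q$. Applying this to irreducible components,
we see that an even scheme $Z$ stays even over $K(Q)$ if $\dim Q>2\dim Z$.

We construct a chain $\Q=F_0\subset F_1\subset\cdots$ of finitely generated subfields of
$\R$. At each stage we keep a finite list of even schemes over $F_j$. There are two
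kinds of steps.

(a) Given $w$, $n$ and $l$, choose $N>dln^2$. Let $F_{j+1}=F_j(x_1,\ldots,x_{cN})$, where
the $x_i$ are real numbers algebraically independent over $F_j$. Let
$\overline\UU_n\subset\PP^{2n^2}$ be the projective closure of $\UU_n$, and let $Z$ be the
closure of $\nu_l^{-1}(g_N)$ in $\overline\UU_n^{\,2dl}$ over $F_{j+1}$.

We claim that $Z$ is even. Suppose that it has a point over an extension $L$ of odd
degree of $F_{j+1}$. The field $L$ is formally real. At a point at infinity of
$\overline\UU_n$ the sum of the squares of the coordinates vanishes, so our point lies
in $\nu_l^{-1}(g_N)$. Now regard the $x_i$ as variables, so that $F_{j+1}$ embeds in
$\R(x_1,\ldots,x_{cN})$. The algebra $L\otimes_{F_{j+1}}\R(x_1,\ldots,x_{cN})$ has a factor
which is a field of odd degree. This contradicts Proposition \ref{prop:unitary}.
We add $Z$ to the list.

(b) Given a positive $a\in F_j$ which is not a sum of squares, let $Q$ be the
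anisotropic quadric
$$au_0^2=u_1^2+\cdots+u_M^2.$$
We take $M$ so large that $\dim Q$ exceeds twice the dimension of every scheme on the
list, and we put $F_{j+1}=F_j(Q)$. To embed this field in $\R$, set $u_0=1$ and take for
$u_1,\ldots,u_{M-1}$ small real numbers algebraically independent over $F_j$.

Both steps keep the listed schemes even. There are countably many tasks, and we
order them so that every triple $(w,n,l)$ and every positive element of every $F_j$ is
eventually treated. Let $F=\bigcup F_j$. None of the listed schemes has an $F$-point.
So for each $(w,n,l)$ some element of $w(\SU_2(F))$ has $w$-length greater than $l$ in
$\UU_n(F)$.
\end{proof}

For groups of other types we use a quadratic twist of the compact form. The role of
the Chern class is then played by the class of a double cover, as in the application
of the Borsuk--Ulam theorem to levels of rings \cite{dlp}.

\begin{theo}
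\label{th:types}
For every irreducible root system other than $G_2$, $F_4$ and $E_8$, there are a field
$F$ and a simple algebraic group $G'$ of that type over $F$, such that $G'(F)$ has
infinite $w$-width for every nontrivial commutator word $w$.
\end{theo}

\begin{proof}
Let $G$ be the simple real group of the given type with $G(\R)$ compact. The types in
the statement are those which admit a hermitian symmetric space \cite{helgason}.
So $G$ has an involution $\sigma$ whose fixed group $H\subset G(\R)$ is connected, with
centre of dimension one. The subgroup $H'=[H,H]$ is closed and meets this centre in a
finite set. Let $\zeta$ span the Lie algebra of the centre.

Let $E=\bigcup_M\R(G^M)$, with $\sigma$ acting diagonally on each $G^M$. Put
$F=E^\sigma$, and let $G'$ be the twist of $G$ by $\sigma$ and the quadratic extension
$E/F$. Then $G'(F)$ is the group of $\sigma$-equivariant rational maps
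$G^M\dashrightarrow G$, for varying $M$. The projections are equivariant, so
$g=\nu_k\colon G^{2dk}\to G$ is an element of $w(G'(F))$.

Suppose that $g$ has $w$-length $l$. Then $g=\nu_l\circ y$ for an equivariant rational
map $y$ from $X=G^M$ to $Y=G^{2dl}$, for some $M\ge2dk$. Take $\pi\colon\tX\to X$ and
$f\colon\tX\to Y$ as in the equivariant case of Proposition \ref{prop:model}, and put
$$T=\{\,x\in X(\R)\mid g(x)\notin H'\,\},\qquad\widetilde T=\pi^{-1}(T)\subseteq\tX(\R).$$
These are $\sigma$-stable open sets. On tuples of elements of $H$ a commutator word
takes values in $H'$. Hence $\sigma$ has no fixed point on $T$, on $\widetilde T$, or on
$f(\widetilde T)$. Let $\omega\in H^1(T/\sigma)$ be the class of the double cover
$T\to T/\sigma$.

We first show that $\omega^{k-1}\ne0$. Choose $\delta>0$ such that
$\exp(t\zeta)\notin H'$ for $0<t\le k\delta$, and such that $\exp(t\zeta)$ lies in the
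neighbourhood $V$ of Proposition \ref{prop:lift}(i) for $0\le t\le\delta$. Define a
path $p\colon I\to G(\R)^{2d}$ as follows. It runs inside the diagonal of
$G(\R)^d\times G(\R)^d$ from the identity to $(a,a)=s(1)$, and then follows
$s(\exp(t\zeta))$ for $0\le t\le\delta$. Thus
$$\nu_1(p(t))=\exp(\lambda(t)\zeta),\qquad0\le\lambda(t)\le\delta,\qquad\lambda(1)=\delta.$$
Extend $p$ to $[-1,1]$ by $p(-t)=\sigma(p(t))$. Since $\sigma$ fixes $\zeta$, we have
$\nu_1(p(-t))=\nu_1(p(t))$. Therefore
$$(t_1,\ldots,t_k)\mapsto(p(t_1),\ldots,p(t_k),1,\ldots,1)$$
maps the boundary of the cube $[-1,1]^k$ into $T$, and carries the antipodal map to
$\sigma$. The pull-back of $\omega$ to $\PP^{k-1}(\R)$ is the standard generator, so
$\omega^{k-1}\ne0$. By Lemma \ref{lem:degree}, the class $\pi^*\omega^{k-1}$ is nonzero on
$\widetilde T/\sigma$.

Now fix a continuous injection $\rho\colon G(\R)\to\R^e$. Applying
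$u\mapsto\rho(u)-\rho(\sigma u)$ to the components of $f$ gives a map
$\widetilde T\to\R^{2dle}\smallsetminus\{0\}$ which carries $\sigma$ to $-1$. So $\pi^*\omega$ is
pulled back from $\PP^{2dle-1}(\R)$, and $k\le2dle$. As $k$ was arbitrary, the width is
infinite.
\end{proof}

\begin{rema}
The fields in Theorems \ref{th:main}--\ref{th:types} have infinite transcendence degree.
We do not decide whether the width is finite over each fixed finitely generated field.
We also leave open the types $G_2$, $F_4$ and $E_8$.
\end{rema}

\begin{rema}
It matters in Example \ref{exam:quat} that the entries of the commutators have norm
one. In a quaternion division algebra $D$, every element of norm one is a single
commutator in $D^*$, by Hilbert's Theorem 90 and the Skolem--Noether theorem.
Our results say nothing about the commutator width of $D^*$ for division algebras of
higher degree.
\end{rema}

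\section{Appendix: A dense subgroup of index two}
\label{sect:app}
Let $D$ be a quaternion division algebra over a number field. By a theorem of
Margulis (see \cite[Chap.~9]{pr}), every noncentral normal subgroup of $\SL_1(D)$ is
open in the topology defined by the finite places at which $D$ ramifies.
Rapinchuk and Segev \cite{rs} proved openness over finitely generated fields for
certain normal subgroups of finite index in $D^*$. We show that Margulis's theorem
does not extend to these fields, even for subgroups of index $2$. The example is not
explained by the reduced Whitehead group, which is trivial for quaternion algebras.

\begin{theo}
\label{th:index}
Let $k\subseteq\R$ be a field, $K=k(x,y,z)$ and $G=\SU_2$. There is a surjective
homomorphism $\deg\colon G(K)\to\Z/2$ whose kernel is dense in the topology defined by
any finite set of nontrivial absolute values of $K$. For $k=\R$ the same holds for every
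simple group $G$ with $G(\R)$ compact.
\end{theo}

\begin{proof}
The manifold $G(\R)$ is $2$-connected, and $\pi_3(G(\R))\cong\Z$ is generated by the
subgroup $\SU_2(\R)$ attached to a long root \cite{bs}. Let $\iota$ be the generator of
$H^3(G(\R))$. It restricts to the generator of $H^3(\SU_2(\R))$. Its pull-back under
multiplication is $\iota\otimes1+1\otimes\iota$, because $H^1$ and $H^2$ vanish.

Given $g\in G(K)$, apply Proposition \ref{prop:model} with $X=\PP^3$ and $L=\R(X)$.
Then $\tX(\R)$ is a closed $3$-manifold, and we put
$$\deg(g)=\langle f^*\iota,[\tX(\R)]\rangle.$$
Any two models with compact real locus are dominated by a third, obtained by resolving
the closure of the graph of the birational map between them. By Lemma \ref{lem:degree},
$\deg(g)$ is independent of the model. Computing on a common model for $g$ and $g'$, we
find $\deg(gg')=\deg(g)+\deg(g')$.

For algebraically independent $p,q,r\in K$, let $v=p\,\mathbf i+q\,\mathbf j+r\,\mathbf k$ and
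$$C(p,q,r)=(1+v)(1-v)^{-1}\in\SU_2(K).$$
The Cayley transform is birational, and the nonreal points of a general real fibre
occur in conjugate pairs. Hence
\begin{equation}
\label{eqn:degree}
\deg C(p,q,r)\equiv[\R(x,y,z):\R(p,q,r)]\pmod2.
\end{equation}

Given finitely many nontrivial absolute values, use weak approximation to choose
$\varphi\in K^*$ of absolute value less than $1$ for each of them. After a projective
change of the coordinates $x,y,z$ over $k$, we may assume that $\varphi$ is regular and
nonzero at the origin and at the generic point of the plane at infinity. The elements
$$\gamma_m=C(\varphi^{2m}x,\varphi^{2m}y,\varphi^{2m}z)$$
tend to $1$ for each of the absolute values.

View $\varphi$ as a rational function of $x$ over $\R(y/x,z/x)$, of degree $e$, say.
It has neither a zero nor a pole at $x=0$ or at $x=\infty$. So $x\varphi^{2m}$ has degree
$1+2me$, and \eqref{eqn:degree} gives $\deg(\gamma_m)=1$. Thus $\deg$ is surjective and its
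kernel is not open. A subgroup of index $2$ which is not open is dense.
\end{proof}

\end{document}
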